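\documentclass{amsart}
\usepackage{amsmath, amssymb, latexsym}
\title{Finitely Generated Maximal Pro-$p$ Galois Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\begin{abstract}
A field with all $p$-power roots of unity and finitely many $p$-th
power classes is shown to have a finite extension satisfying
Bogomolov's freeness conjecture and Positselski's Koszulity
conjecture.  It follows that the maximal pro-$p$ Galois group of the
field, unless trivial, has Euler characteristic at most zero.
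\end{abstract}

\maketitle

\section{Introduction}

This section states our results and their background.  The
definitions and the theorems we quote come in Sections 2 and 3.

Fix a prime $p$.  Throughout, $F$ is a field of characteristic not $p$
that contains all roots of unity of $p$-power order.  Let $F(p)$ be the
compositum of its finite Galois $p$-extensions.  We study the
\textit{maximal pro-$p$ Galois group} $G_F(p) =
\operatorname{Gal}(F(p)/F)$.  It is finitely generated exactly when
$F^\times/F^{\times p}$ is finite.  Its Betti numbers are $b_k = \dim
H^k(G_F(p), \Fp)$.  In particular, $b_1$ counts its generators and $b_2$
counts its relations.

Which pro-$p$ groups arise in this way is unknown.  Efrat's elementary
type conjecture \cite{efrat} predicts that the finitely generated ones
are built from $\Zp$ and Demushkin groups by taking free products and
direct products with $\Zp$.  Two further conjectures concern all
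fields.  Bogomolov's conjecture \cite{bogomolov}, in the form given by
Positselski \cite{positselski}, says that the commutator subgroup of
$G_F(p)$ is a free pro-$p$ group.  Positselski's conjecture
\cite{positselski, numberfield} says that the cohomology algebra of
$G_F(p)$ is Koszul.

Both conjectures hold for groups of elementary type \cite{qw, mpqt}.
Koszulity is also known for local and global fields \cite{numberfield},
and for groups with at most two relations \cite{fewrelations}.  Much
less is known about an arbitrary finitely generated $G_F(p)$.  For
example, nontrivial groups of elementary type have Euler characteristic
at most zero, which in cohomological dimension two means $b_2 < b_1$.
The best unconditional bound that we know of is $b_2 \leq
\binom{b_1}{2}$ \cite{quadrelli}.  Even if Koszulity is assumed, the
Hilbert series in dimension two gives only $b_2 \leq b_1^2/4$.

We prove that both conjectures hold after a finite extension, and
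thereby determine the sign of the Euler characteristic.

\begin{theorem}\label{maintheorem}
Suppose that $G_F(p)$ is finitely generated, of cohomological dimension
$m \geq 1$.  Then there is a finite extension $K$ of $F$ in $F(p)$ such
that $U = G_K(p)$ has the following properties.
\begin{enumerate}
\item[(a)] It has a free closed normal subgroup with quotient
$\Zp^{m-1}$.  In particular, its commutator subgroup is free.
\item[(b)] Its cohomology algebra $H^*(U,\Fp)$ is Koszul.
\item[(c)] Its Betti numbers form the clique vector of a threshold
graph.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{euler}
If $G_F(p)$ is finitely generated and nontrivial, then $\sum_k (-1)^k
b_k \leq 0$.  In particular, if it has cohomological dimension two, then
it has fewer relations than generators.
\end{corollary}

The corollary concerns $F$ itself, and it is sharp.  If $F_0$ is an
algebraic extension of $\mathbb{C}(s)$ with $G_{F_0}(p)$ free of rank
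$d-1$, then $F_0((t))$ has group $\Zp \times G_{F_0}(p)$, with Betti
numbers $1, d, d-1$.

For absolute Galois groups with few relations, no extension is needed.

\begin{theorem}\label{few}
Suppose that the absolute Galois group of $F$ is a nontrivial finitely
generated pro-$p$ group with fewer than $p$ relations.  Then
Theorem~\ref{maintheorem} holds with $K = F$.
\end{theorem}

Outside this case we do not prove either conjecture for $F$ itself, and
we do not prove the elementary type conjecture.

Our plan is taken from Frohmader's proof \cite{frohmader} of the
Kalai-Eckhoff conjecture on flag complexes.  He selects a vertex lying
in the most cliques of a given size, uses this choice to dominate the
other vertices, and applies induction to its link, which has smaller
clique number.  In the exterior face ring of the complex, his vertex is
the one for which multiplication has the largest rank, and the link is
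the quotient by its annihilator.  We select a homomorphism to $\Zp$ of
largest rank, allowing it to be defined on any open subgroup.  Its
kernel serves as the link, and cohomological dimension replaces the
clique number.

Several other ideas are borrowed.  Deforming a map of maximal rank goes
back to Flanders \cite{flanders}, and to Green and Lazarsfeld \cite{gl}
for cohomology.  The integrality of ranks in Lemma~\ref{ranks} is the
usual argument for Iwasawa algebras of torsion-free groups; see
\cite{ab}.  The nearest results that we know are for discrete groups.
They are Kielak's virtual fibering theorem \cite{kielak}, and the work
relating coherence to the second $\ell^2$-Betti number \cite{kkw, fls}.
Ranks over pro-$p$ groups that are free-by-$\Zp$ are studied in
\cite{js}.  We use none of these results in the proofs.

Section 2 sets up ranks for pro-$p$ groups.  Section 3 records what we
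need from the norm residue theorem, and describes the cohomology
algebras that will appear.  Section 4 proves the three statements above.

\section{Preliminaries on pro-$p$ groups}

Subgroups, including commutator subgroups, are closed, and homomorphisms
are continuous.  We write $H^k(N)$ and $H_k(N)$ for the cohomology and
homology of a pro-$p$ group $N$ with coefficients in $\Fp$.  These are
Pontryagin dual to each other.  We put $b_k(N) = \dim H^k(N)$.

The following facts can be found in \cite{nsw}.  The cohomological
dimension $\cd N$ is the largest $k$ with $H^k(N) \neq 0$, and $N$ is
free exactly when $H^2(N) = 0$.  Passing to a subgroup does not increase
the dimension.  Passing to an open subgroup preserves it when it is
finite.  When $H^*(N)$ is finite, the Euler characteristic of an open
subgroup is that of $N$ multiplied by the index.

We will also extend classes to open subgroups.  Let $N$ be a subgroup of
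$G$, and let $V$ be open in $N$.  By continuity, every class in $H^1(V)$
extends to an open subgroup $U$ of $G$ with $N \cap U = V$.  We may take
$U$ inside any given open subgroup containing $V$.

Our induction passes through groups with infinitely many generators, but
they retain a weaker finiteness property.

\begin{definition}
\textup{A pro-$p$ group $N$ is \textit{tame} if $\cd N$ is finite and
$H^k(N)$ is finite for every $k \geq 2$.}
\end{definition}

Let $N$ be tame, and let $P$ be a minimal free resolution of $\Fp$ by
profinite $\Fp[[N]]$-modules.  Thus $P_k$ is a product of copies of
$\Fp[[N]]$ indexed by a basis of $H^k(N)$, and the differentials vanish
modulo the augmentation ideal.  Over an open subgroup $V$, this is a
free resolution with ranks multiplied by $[N:V]$.  Hence $V$ is tame.

Given a homomorphism $\phi : V \to A$ with $A \cong \Zp^s$, form the
complex
$$C(V,\phi) = \Fp[[A]] \mathbin{\widehat{\otimes}}_{\Fp[[V]]} P.$$
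The ring $\Fp[[A]]$ is a power series ring in $s$ variables.  If $\phi$
is surjective, the homology of this complex is $H_*(\ker \phi)$, by
Shapiro's lemma.  The differential $\partial_2 : C_2 \to C_1$ is a matrix
with $[N:V]\,b_2(N)$ columns and possibly infinitely many rows.  Its
rank is the largest size of a nonzero minor.

\begin{definition}
\textup{The \textit{rank} $\rho(V,\phi)$ is the rank of $\partial_2$ in
$C(V,\phi)$, divided by $[N:V]$.}
\end{definition}

Note that $0 \leq \rho(V,\phi) \leq b_2(N)$.

\begin{lemma}\label{ranks}
Ranks have the following properties.
\begin{enumerate}
\item[(i)] If $\alpha : A \to \Zp^t$, then $\rho(V,\alpha\phi) \leq
\rho(V,\phi)$, with equality if $\alpha$ is injective.
\item[(ii)] There is some $\alpha : A \to \Zp$ with
$\rho(V,\alpha\phi) = \rho(V,\phi)$.
\item[(iii)] If $V'$ is open in $V$, then $\rho(V',\phi) \geq
\rho(V,\phi)$.
\item[(iv)] If $V$ and $\ker\phi$ are normal in $N$, and $N/\ker\phi$ is
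torsion-free, then $\rho(V,\phi)$ is an integer.
\end{enumerate}
\end{lemma}

Proof.  The ring homomorphism induced by $\alpha$ takes minors to
minors, and it is injective if $\alpha$ is.  This gives (i).

For (ii), let $f \in \Fp[[X_1, \dots, X_s]]$ be a nonzero minor of the
largest size, where the $1+X_i$ are a basis of $A$.  Order monomials
lexicographically, with $X_s$ most significant, and let $X^\mu$ be the
least one occurring in $f$.  Choose powers $w_1, \dots, w_s$ of $p$ with
$w_i > \sum_{j<i} \mu_j w_j$, and let $\alpha$ send the $i$-th basis
element to $w_i$.  The induced map to $\Fp[[T]]$ sends $X_i$ to
$T^{w_i}$.  Every other monomial of $f$ acquires a larger degree than
$X^\mu$, so the image of $f$ is nonzero.

For (iii), the complex $C(V',\phi)$ is obtained from $P$ by tensoring
over $\Fp[[V]]$ with $\Fp[[A]] \otimes \Fp[V' \backslash V]$, on which $V$
acts diagonally.  As $V$ is pro-$p$, the second factor has a filtration
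with trivial one-dimensional quotients.  So the new matrix $\partial_2$
is block triangular, with $[V:V']$ copies of the old one on the
diagonal.

For (iv), we may assume by (i) that $\phi$ is surjective.  Then $\Gamma =
N/\ker\phi$ contains $A$ with index $[N:V]$, and $C(V,\phi)$ is a complex
of modules over the Noetherian local ring $\Fp[[\Gamma]]$.  A
torsion-free pro-$p$ group has the same cohomological dimension as each
of its open subgroups \cite{serre}, so $\cd\Gamma$ is finite.  Therefore
the finitely generated module $\ker\partial_2$ has a finite resolution by
finitely generated free $\Fp[[\Gamma]]$-modules.  Its rank over
$\Fp[[A]]$ is then divisible by $[N:V]$.  So is the rank of $C_2$, and
hence so is the rank of $\partial_2$. $\Box$

Next we look at a single homomorphism to $\Zp$.  Let $V$ be tame, let
$\chi : V \to \Zp$ be surjective with kernel $L$, and put $V_n =
\chi^{-1}(p^n\Zp)$.  Write $\Lambda = \Fp[[V/L]] = \Fp[[T]]$, where $1+T$
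generates $V/L$.  Then $\Fp[[V_n/L]] = \Fp[[T^{p^n}]]$.  These rings act
on the homology and cohomology of $L$.

\begin{definition}
\textup{In this situation, $\Theta$ denotes the $\Lambda$-torsion
submodule of $H_1(L)$, and $E$ denotes the subspace of $H^1(L)$
orthogonal to $\Theta$.}
\end{definition}

Neither $\Theta$ nor $E$ changes when $V$ is replaced by $V_n$.

\begin{lemma}\label{tower}
The module $\Theta$ is finite, $E$ has finite codimension in $H^1(L)$,
and $TE = E$.  If $L$ is tame, then $E \cdot H^1(L) = 0$.  If moreover
$\cd V \geq 2$, then $\cd L < \cd V$.
\end{lemma}

Proof.  Let $C = C(V,\chi)$, formed from the minimal resolution for $V$.
The module $\im\partial_2$ is finitely generated, and $C_1$ is a product
of copies of $\Lambda$.  So the projection to some finite set of
coordinates is injective on $\im\partial_2$.  It is then also injective
on the module $M$ of all elements of $C_1$ having a nonzero multiple in
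$\im\partial_2$.  Thus $M$ is finitely generated, and $\Theta =
M/\im\partial_2$ is finite.  Its dual is $H^1(L)/E$.  The dual of $E$ is
the torsion-free module $H_1(L)/\Theta$, so $TE = E$.

Suppose that $L$ is tame, and let $y \in H^1(L)$.  Some $V_n$ fixes $y$,
so multiplication by $y$ commutes with $T^{p^n}$.  Hence $T^{p^n}(yE) =
yE$.  A power of $T$ kills the finite module $H^2(L)$, so $yE = 0$.

Finally, let $m = \cd V \geq 2$.  Then $H_m(L)$ is a finite submodule of
the free $\Lambda$-module $C_m$, so it is zero. $\Box$

\section{The norm residue theorem and its consequences}

Theorem~\ref{maintheorem} uses only two facts about Galois groups.  The
first is the theorem of Rost and Voevodsky \cite{voevodsky}, which we
need in the following form.

\begin{theorem}[Rost-Voevodsky]\label{normresidue}
If a field $K$ contains a primitive $p$-th root of unity, then the
algebra $H^*(G_K(p))$ is generated by $H^1(G_K(p))$.
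\end{theorem}

The theorem is usually stated for the absolute Galois group.  Applying
that statement to $K(p)$ shows that the absolute Galois group of $K(p)$
has no higher cohomology with coefficients in $\Fp$.  So the absolute
Galois group of $K$ has the same cohomology as $G_K(p)$.

The second fact is Kummer theory.  If $F \subseteq K \subseteq F(p)$,
then the abelianization of $G_K(p)$ is $\operatorname{Hom}(K^\times,
\Zp)$, which is torsion-free.  Every subgroup of $G_F(p)$ is of the form
$G_K(p)$, so $G_F(p)$ belongs to the following class.

\begin{definition}
\textup{A pro-$p$ group $G$ is \textit{admissible} if, for every subgroup
$N$, the algebra $H^*(N)$ is generated in degree one and $N/[N,N]$ is
torsion-free.}
\end{definition}

Let $G$ be admissible.  Then $G$ is torsion-free, and for any subgroup
$N$, every class in $H^1(N)$ lifts to a homomorphism $N \to \Zp$.  Such a
class has square zero, even for $p = 2$, where the square is the
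Bockstein.  So $H^*(N)$ is a quotient of the exterior algebra on
$H^1(N)$.  In particular, $G$ is tame if it is finitely generated.

\begin{lemma}\label{torsionfree}
If $U$ is an open normal subgroup of an admissible group $G$, then
$G/[U,U]$ is torsion-free.
\end{lemma}

Proof.  Suppose that a positive power of $g$ lies in $[U,U]$, and let $W$
be generated by $g$ and $U$.  Since $W/[W,W]$ is torsion-free, $g \in
[W,W]$.  Since $W/U$ is cyclic, $[W,W] \subseteq U$.  Thus $g \in U$, and
as $U/[U,U]$ is torsion-free, $g \in [U,U]$. $\Box$

Theorem~\ref{few} needs one more known result.

\begin{theorem}[Voevodsky, Bass-Tate]\label{annihilator}
Suppose that a field $K$ contains a primitive $p$-th root of unity, and
that its absolute Galois group $N$ is pro-$p$.  For every $x \in H^1(N)$,
the annihilator of $x$ in $H^*(N)$ is generated by elements of degree
one when $x \neq 0$.
\end{theorem}

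This is a combination of two statements.  Replace $K$ by its perfect
closure, and let $N' = \ker x$.  By \cite[Proposition 5.2]{voevodsky2},
the annihilator of $x$ is the image of corestriction from $H^*(N')$.  By
\cite[Corollary I.5.3]{basstate} and the norm residue theorem, $H^k(N') =
H^1(N') \cdot \res H^{k-1}(N)$ for $k \geq 1$.  The projection formula
then gives the theorem.

We now describe the algebras that our proof produces.  An
\textit{algebra} will mean a nonzero graded quotient of an exterior
algebra over $\Fp$, possibly with infinitely many generators.

\begin{definition}
\textup{An algebra $A$ is a \textit{cone} over an algebra $B$, with
\textit{apex} $x$, if $x \in A_1$ is nonzero, the ideals $\ann(x)$ and
$xA$ agree in all degrees $k \geq 2$, and $A/\ann(x) \cong B$.  An algebra
is \textit{layered} if it is obtained from $\Fp$ by taking cones finitely
many times.}
\end{definition}

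For example, an algebra with $A_2 = 0$ is either $\Fp$ or a cone over
$\Fp$, so it is layered.

A finite-dimensional algebra $A$ is \textit{Koszul} if
$\Tor^A_i(\Fp,\Fp)$ is concentrated in degree $i$ for every $i$.  A
\textit{threshold graph} is one built by adding vertices one at a time,
each adjacent either to all earlier vertices or to none.  Its
\textit{clique vector} $(c_0, c_1, \dots)$ lists the number $c_k$ of
cliques on $k$ vertices.

\begin{lemma}\label{layered}
Let $A$ be a layered algebra.
\begin{enumerate}
\item[(i)] If $E \subseteq A_1$ is a subspace with $E \cdot A_1 = 0$, then
$A/E$ is layered.
\item[(ii)] If $A$ is finite-dimensional, then it is Koszul, and the
numbers $\dim A_k$ form the clique vector of a threshold graph.  If also
$A \neq \Fp$, then $\sum_k (-1)^k \dim A_k \leq 0$.
\end{enumerate}
\end{lemma}

Proof.  We may assume that $A$ is a cone with apex $x$ over a layered
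algebra $B$.  Let $Y$ be the part of $\ann(x)$ in degree one, and note
that $x \in Y$.

Part (i) is clear if $A_2 = 0$.  Otherwise $xA_1 \neq 0$, since $xA_1 = 0$
would give $A_2 = \ann(x)_2 = xA_1 = 0$.  Thus $x \notin E$, while $E
\subseteq Y$.  So $A/E$ is again a cone over $B$.

For (ii), multiplication by $x$ identifies $B_{k-1}$ with $(xA)_k$.  The
Hilbert series therefore satisfy
$$A(t) = (1+t)B(t) + (\dim Y - 1)\,t.$$
This is how the clique vector of a graph changes when we add one vertex
adjacent to all others, followed by $\dim Y - 1$ isolated vertices.  The
claim on clique vectors follows by induction, and $A(-1) = 1 - \dim Y
\leq 0$.

Koszulity follows from the filtration argument of \cite{ctv}.  Choose a
basis $z_1, \dots, z_d$ of $A_1$ by listing $x$, then the rest of a basis
of $Y$, and then lifts of the basis chosen recursively for $B_1$.  Let
$I_j = (z_1, \dots, z_j)$.  Each colon ideal $I_{j-1} : z_j$ equals some
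$I_l$.  Indeed, for $j = 1$ it is the ideal generated by $Y$.  For $1 < j
\leq \dim Y$ it is $I_d$, because $YA_1 \subseteq xA_1$.  For $j > \dim Y$
the claim follows from the same claim for $B$.  We thus have exact
sequences
$$0 \to (A/I_l)(-1) \to A/I_{j-1} \to A/I_j \to 0.$$
Induction on $i$, and for fixed $i$ on $j$, shows that
$\Tor^A_i(A/I_j,\Fp)$ is concentrated in degree $i$.  Now take $j = d$.
$\Box$

Cones arise from homomorphisms to $\Zp$ as follows.  We keep the notation
of Lemma~\ref{tower}.

\begin{lemma}\label{cone}
Let $V$ be a tame admissible group, and let $\chi : V \to \Zp$ be
surjective with tame kernel $L$.  Suppose that $T$ kills $\Theta$ and
kills $H_k(L)$ for all $k \geq 2$.  Then $H^*(V)$ is a cone over
$H^*(L)/E$ with apex $x = \chi \bmod p$, and the quotient map is induced
by restriction.
\end{lemma}

Proof.  Put $A = H^*(V)$ and $B = H^*(L)/E$.  The latter is an algebra by
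Lemma~\ref{tower}.  Since $T$ kills $H^1(L)/E$ and $TE = E$, we have
$TH^1(L) = E$.  In all other degrees $T$ acts as zero.  So $B =
H^*(L)/TH^*(L)$.

As $\cd\Zp = 1$, the Hochschild-Serre spectral sequence reduces to exact
sequences
$$0 \to B_{k-1} \to A_k \stackrel{\res}{\longrightarrow} H^k(L)^{V/L}
\to 0.$$
Let $\pi : A \to B$ be induced by restriction.  The spectral sequence is
multiplicative, so the first map sends $\pi(a)$ to $\pm xa$.  Hence
$\ann(x) = \ker\pi$.

The map $\pi$ is surjective.  This is immediate in degrees other than
one.  If $c \in H^1(L)$, then $Tc = Te$ for some $e \in E$, so $c - e$ is
invariant and is a restriction.  It follows that $\ker(\res) = xA$.  In
degrees $k \geq 2$ the maps $\pi$ and $\res$ coincide, so $\ann(x)$ and
$xA$ agree there. $\Box$

Whenever $L$ is tame, the hypothesis on $T$ can be met by replacing $V$
with $V_n$ for large $n$.  This replaces $T$ by $T^{p^n}$, and the
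modules to be killed are finite and finite in number.

\section{Proof of the main theorem}

We first show that a tame subgroup has a link which is again tame.  This
is the step that uses an extremal choice.

\begin{lemma}\label{mainlemma}
Let $G$ be a finitely generated admissible group, and let $N$ be a
nontrivial tame subgroup.  Then there are an open subgroup $U$ of $G$ and
a homomorphism $\chi : U \to \Zp$, nontrivial on $N \cap U$, such that $L
= N \cap \ker\chi$ is tame.
\end{lemma}

Proof.  Consider all pairs $(U,\phi)$ with $U$ open in $G$ and $\phi : U
\to \Zp^s$ for some $s$.  Write $\rho(U,\phi)$ for the rank of the
restriction of $\phi$ to the open subgroup $N \cap U$ of $N$.

We claim that some pair has the largest rank.  Given $(U,\phi)$, choose
$U_0 \subseteq U$ open and normal in $G$, and let $\phi_0 : U_0 \to
U_0/[U_0,U_0]$ be the quotient map.  Its target is finitely generated and
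torsion-free, so $(U_0,\phi_0)$ is a pair.  The restriction of $\phi$ to
$U_0$ factors through $\phi_0$.  By Lemma~\ref{ranks}(iii) and (i),
$$\rho(U,\phi) \leq \rho(U_0,\phi) \leq \rho(U_0,\phi_0).$$
The last number is an integer, by Lemmas~\ref{torsionfree} and
\ref{ranks}(iv).  All ranks are at most $b_2(N)$, so the claim follows.

By Lemma~\ref{ranks}(ii), the largest rank is attained by a pair
$(U,\chi)$ with $\chi : U \to \Zp$.  Let $V = N \cap U$, which is
nontrivial because $N$ is torsion-free.  We may assume that $\chi$ is
nontrivial on $V$.  If it is not, extend a nonzero class of $H^1(V)$ to an
open subgroup of $G$ meeting $N$ in $V$, and lift it to a homomorphism to
$\Zp$.  By Lemma~\ref{ranks}(i), the resulting pair has at least as large
a rank.

Let $L = V \cap \ker\chi$.  Identify $V/L$ with $\Zp$, and define $V_n$,
$\Theta$ and $E$ as in Section 2.  Fix any $y \in H^1(L)$.  We will show
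that $yE = 0$.

The class $y$ extends to some $V_n$, and from there to an open subgroup
$U' \subseteq U$ with $N \cap U' = V_n$.  Lift the extension to $\psi : U'
\to \Zp$.  Lemma~\ref{ranks} and the choice of $(U,\chi)$ give
$$\rho(U,\chi) \leq \rho(U',\chi) \leq \rho(U',(\chi,\psi)) \leq
\rho(U,\chi),$$
so equality holds throughout.

Regard $(\chi,\psi)$ as a map from $V_n$ to $V_n/L \times \Zp$, and let $C
= C(V_n,(\chi,\psi))$.  This is a complex over $R = \Lambda_n[[S]]$, where
$\Lambda_n = \Fp[[T^{p^n}]]$ and $1+S$ generates the second factor.  The
complex $C/SC$ has homology $H_*(L)$.  By the equalities above,
$\partial_2$ has the same rank $\ell$ in $C$ as in $C/SC$.

Let $z$ be a $2$-cycle of $C/SC$.  We claim that some nonzero
$\Lambda_n$-multiple of $z$ lifts to a cycle of $C$.  Choose $\ell$ rows of
$\partial_2$ that are linearly independent modulo $S$.  They span all the
rows over the fraction field of $R$, so they have the same kernel as
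$\partial_2$.  Over the discrete valuation ring $R_{(S)}$, they define a
surjection onto $R_{(S)}^{\,\ell}$.  This surjection splits, so $z$ lifts to
an element of its kernel.  Clearing a denominator not divisible by $S$
proves the claim.

Now consider the exact sequence
$$0 \to C/SC \stackrel{S}{\longrightarrow} C/S^2C \to C/SC \to 0$$
and its $\Lambda_n$-linear connecting map $\delta : H_2(L) \to H_1(L)$.  By
the claim, every element of $H_2(L)$ has a nonzero multiple in
$\ker\delta$.  Hence $\im\delta \subseteq \Theta$.

By Shapiro's lemma, $\delta$ is also the connecting map for the sequence
of $L$-modules
$$0 \to \Fp \to \Fp[S]/(S^2) \to \Fp \to 0,$$
where $g \in L$ acts on the middle term by $1 + y(g)S$.  So, up to sign,
$\delta$ is dual to multiplication by $y$ from $H^1(L)$ to $H^2(L)$.  For
$e \in E$ and $z \in H_2(L)$, we obtain
$$\langle ye, z\rangle = \pm\langle e, \delta z\rangle = 0,$$
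since $E$ is orthogonal to $\Theta$.  Thus $yE = 0$.

As $y$ was arbitrary, $E \cdot H^1(L) = 0$.  The algebra $H^*(L)$ is
generated in degree one, so for $k \geq 2$ the space $H^k(L)$ is a quotient
of the $k$-th exterior power of $H^1(L)/E$.  The space $H^1(L)/E$ is finite
by Lemma~\ref{tower}.  Hence $L$ is tame. $\Box$

Induction on the dimension now gives a statement from which
Theorem~\ref{maintheorem} follows quickly.

\begin{theorem}\label{restate}
Let $G$ be a finitely generated admissible group, let $m \geq 1$, and let
$N$ be a tame subgroup with $\cd N \leq m$.
\begin{enumerate}
\item[(i)] There are an open subgroup $U$ of $G$ and a homomorphism $\phi :
U \to \Zp^{m-1}$ such that $N \cap \ker\phi$ is free.
\item[(ii)] Some open subgroup of $N$ has a layered cohomology algebra.
\end{enumerate}
\end{theorem}

Proof.  If $H^2(N) = 0$, then $N$ is free and $H^*(N)$ is layered, so there
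is nothing to prove.  Otherwise $m \geq 2$.  Take $U$, $\chi$ and $L$ from
Lemma~\ref{mainlemma}, and put $V = N \cap U$.  We have $\cd V = \cd N \geq
2$, so $\cd L \leq m-1$ by Lemma~\ref{tower}.  The inductive hypothesis
therefore applies to $L$.

It gives $\phi' : U' \to \Zp^{m-2}$ with $L \cap \ker\phi'$ free.  The map
$(\chi,\phi')$ on $U \cap U'$ proves (i).

It also gives an open subgroup $L'$ of $L$ with $H^*(L')$ layered.  Choose
$V'$ open in $V$ with $V' \cap L = L'$.  Both $V'$ and $L'$ are tame, and
$V'/L' \cong \Zp$.  By Lemma~\ref{cone} and the remark after it, the
cohomology of some open subgroup of $V'$ is a cone over $H^*(L')/E'$, where
$E' \cdot H^1(L') = 0$.  This quotient is layered by
Lemma~\ref{layered}(i), which proves (ii). $\Box$

Proof of Theorem~\ref{maintheorem} and Corollary~\ref{euler}.  Let $G =
G_F(p)$.  Part (i) of Theorem~\ref{restate}, with $N = G$, gives an open
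subgroup with a homomorphism $\phi$ to $\Zp^{m-1}$ whose kernel is free.
Part (ii), applied to this subgroup, gives a smaller open subgroup $U$ with
layered cohomology.  Let $K$ be the fixed field of $U$.

The kernel of $\phi$ on $U$ is free, and its image is $\Zp^j$ for some $j
\leq m-1$.  As $m = \cd U \leq 1 + j$, we have $j = m-1$.  This is (a).
Lemma~\ref{layered}(ii) gives (b) and (c), and shows that the Euler
characteristic of $U$ is at most zero.  Dividing by $[G:U]$ gives the
corollary. $\Box$

When there are fewer than $p$ relations, the extremal choice can be made in
$H^1$ itself, and we never need to leave $G$.

Proof of Theorem~\ref{few}.  Let $G$ be the absolute Galois group of $F$.
For a subgroup $N$, call $e \in H^1(N)$ \textit{null} if $e \cdot H^1(N) =
0$.  Suppose that $N$ is tame, that $\cd N \leq m$ with $m \geq 1$, that
$b_2(N) < p$, and that every class in $H^1(N)$ is the sum of a null class
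and a restriction from $G$.  We show by induction on $m$ that $H^*(N)$ is
layered, and that $N \cap \ker\phi$ is free for some $\phi : G \to
\Zp^{m-1}$.  Taking $N = G$ and arguing as in the previous proof then gives
the theorem.

Let $A = H^*(N)$.  As before, we may assume that $A_2 \neq 0$.  Choose $x
\in A_1$ with $\ell = \dim xA_1$ as large as possible, so that $1 \leq \ell <
p$.  After changing $x$ by a null class, we may assume that it is a
restriction from $G$.

We claim that if $w, y \in A_1$ and $xw = 0$, then $yw \in xA_1$.  Suppose
not, and choose $a_1, \dots, a_\ell$ so that the $xa_i$ form a basis of
$xA_1$.  The vectors
$$(x+sy)a_1, \ \dots, \ (x+sy)a_\ell, \ yw$$
are independent for $s = 0$.  So one of their maximal minors is a polynomial
$D(s)$ of degree at most $\ell$ with $D(0) \neq 0$.  For nonzero $s \in \Fp$,
all $\ell+1$ vectors lie in $(x+sy)A_1$, because $(x+sy)w = s\,yw$.  By the
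choice of $x$, we get $D(s) = 0$.  The coefficient of $s^\ell$ also
vanishes, because $ya_1, \dots, ya_\ell, yw$ lie in $yA_1$.  Thus $D$ has
degree at most $\ell - 1 < p-1$ and has $p-1$ roots, a contradiction.

By the claim and Theorem~\ref{annihilator}, the ideals $\ann(x)$ and $xA$
agree in all degrees $k \geq 2$.  Lift $x$ to $\chi : G \to \Zp$.  This map
is surjective on $N$, since $x \neq 0$.  Let $L = N \cap \ker\chi$ and $C =
C(N,\chi)$.

Because $P$ is minimal, the differential of $C$ is $T\partial'$ for some
differential $\partial'$.  Let $C'$ be the complex with the same terms and
with differential $\partial'$.  Modulo $T$, the map $\partial'$ is dual to
multiplication by $\pm x$ on $A$, so $C'/TC'$ is exact in degrees $k \geq 2$.
The long exact sequence for multiplication by $T$, together with Nakayama's
lemma, shows that $H_k(C') = 0$ for $k \geq 2$ and that $H_1(C')$ is
torsion-free.  Since $H_k(L) = \ker\partial'_k / T\im\partial'_{k+1}$, we get
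$$H_k(L) = \im\partial'_{k+1}/T\im\partial'_{k+1} \quad (k \geq 2), \qquad
\Theta = \im\partial'_2/T\im\partial'_2.$$
These modules are finite and are killed by $T$.

So $L$ is tame, $\cd L \leq m-1$ by Lemma~\ref{tower}, and $A$ is a cone over
$H^*(L)/E$ with apex $x$ by Lemma~\ref{cone}.  In particular, $b_2(L) \leq
b_2(N) < p$.  The null classes of $N$ lie in $\ann(x)$, so $H^1(G)$ maps onto
$H^1(L)/E$.  The classes in $E$ are null by Lemma~\ref{tower}.  Hence the
inductive hypothesis applies to $L$.  It shows that $H^*(L)$ is layered, and
then $A$ is layered by Lemma~\ref{layered}(i).  It also gives $\phi' : G \to
\Zp^{m-2}$ with $L \cap \ker\phi'$ free, and we take $\phi = (\chi,\phi')$.
$\Box$

\begin{thebibliography}{99}

\bibitem{ab} K. Ardakov and K. A. Brown, Primeness, semiprimeness and
localisation in Iwasawa algebras, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{basstate} H. Bass and J. Tate, The Milnor ring of a global field,
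in: Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973.

\bibitem{bogomolov} F. A. Bogomolov, On the structure of Galois groups of
the fields of rational functions, Proc. Sympos. Pure Math. 58, Part 2,
Amer. Math. Soc., 1995.

\bibitem{ctv} A. Conca, N. V. Trung and G. Valla, Koszul property for
points in projective spaces, Math. Scand. 89 (2001).

\bibitem{efrat} I. Efrat, Pro-$p$ Galois groups of algebraic extensions of
$\mathbb{Q}$, J. Number Theory 64 (1997).

\bibitem{fls} S. P. Fisher, M. Linton and P. S\'anchez-Peralta, Coherent
RFRS groups, preprint.

\bibitem{flanders} H. Flanders, On spaces of linear transformations with
bounded rank, J. London Math. Soc. 37 (1962).

\bibitem{frohmader} A. Frohmader, Face vectors of flag complexes, Israel J.
Math. 164 (2008), 153--164.

\bibitem{gl} M. Green and R. Lazarsfeld, Deformation theory, generic
vanishing theorems, and some conjectures of Enriques, Catanese and
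Beauville, Invent. Math. 90 (1987).

\bibitem{js} A. Jaikin-Zapirain and H. Souza, Sylvester domains and pro-$p$
groups, preprint, 2024.

\bibitem{kielak} D. Kielak, Residually finite rationally solvable groups and
virtual fibring, J. Amer. Math. Soc. 33 (2020).

\bibitem{kkw} D. Kielak, R. Kropholler and G. Wilkes, $\ell^2$-Betti numbers
and coherence of random groups, J. London Math. Soc. 106 (2022).

\bibitem{mpqt} J. Min\'a\v{c}, F. W. Pasini, C. Quadrelli and N. D. T\^an,
Koszul algebras and quadratic duals in Galois cohomology, Adv. Math. 380
(2021).

\bibitem{nsw} J. Neukirch, A. Schmidt and K. Wingberg, Cohomology of Number
Fields, 2nd ed., Springer, 2008.

\bibitem{positselski} L. Positselski, Koszul property and Bogomolov's
conjecture, Int. Math. Res. Not. (2005), no.~31.

\bibitem{numberfield} L. Positselski, Galois cohomology of a number field is
Koszul, J. Number Theory 145 (2014).

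\bibitem{quadrelli} C. Quadrelli, Bloch-Kato pro-$p$ groups and locally
powerful groups, Forum Math. 26 (2014).

\bibitem{fewrelations} C. Quadrelli, Pro-$p$ groups with few relations and
universal Koszulity, Math. Scand. 127 (2021).

\bibitem{qw} C. Quadrelli and T. Weigel, Oriented pro-$\ell$ groups with the
Bogomolov-Positselski property, Res. Number Theory 8 (2022).

\bibitem{serre} J.-P. Serre, Sur la dimension cohomologique des groupes
profinis, Topology 3 (1965).

\bibitem{voevodsky2} V. Voevodsky, Motivic cohomology with
$\mathbb{Z}/2$-coefficients, Publ. Math. Inst. Hautes \'Etudes Sci. 98
(2003).

\bibitem{voevodsky} V. Voevodsky, On motivic cohomology with
$\mathbb{Z}/l$-coefficients, Ann. of Math. 174 (2011).

\end{thebibliography}

\end{document}
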